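\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sn}{\overline{\R^{n}}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\begin{document}
\title{The identity theorem for Beltrami systems\\ and quasiregular dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove unique continuation for Beltrami systems with bounded measurable coefficients in every dimension $n\geq3$. Two solutions are equal if they agree on a set of positive measure, or to a fixed finite order at one unbranched point. This gives an identity theorem for the dynamics of uniformly quasiregular mappings. The main step is to show that every local flow of $K$-quasiconformal mappings on $\R^n$ extends to a flow on the $n$-sphere.
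\end{abstract}

\section{Introduction}

A mapping is uniformly $K$-quasiregular, or $K$-uqr, if each of its iterates is $K$-quasiregular. Montel's theorem holds in this setting, and much of the Fatou--Julia theory follows from it. For instance, Fletcher and Nicks \cite{FN} showed that the Julia set of a non-injective uqr mapping of $\R^n$ is the boundary of its escaping set. See \cite{HMM,Fletcher} for the study of fixed points and invariant domains, and \cite{FM,Nicks} for recent examples.

Complex dynamics also makes constant use of the identity theorem. This has no analogue for general quasiregular mappings, which can be altered inside any small ball. Uniformly quasiregular mappings are more rigid. Iwaniec and Martin \cite{IM} showed that the iterates of a uqr mapping of the sphere $\Sn$ all satisfy a single \emph{Beltrami system}
\begin{equation}\label{beltrami}
f'(x)^{t}\,H(f(x))\,f'(x)=J_f(x)^{2/n}\,G(x)\quad\text{for almost every } x,
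\end{equation}
with $G=H$. In general, $G$ and $H$ are Borel functions on domains $\Omega$ and $\Omega'$, whose values are symmetric matrices with determinant one and eigenvalues in some interval $[1/\Lambda,\Lambda]$. A \emph{solution} is a continuous mapping $f:\Omega\to\Omega'$ of class $W^{1,n}_{loc}$ which satisfies $J_f\geq0$ and (\ref{beltrami}). Solutions are quasiregular, with dilatation bounded in terms of $n$ and $\Lambda$. The appropriate form of the identity theorem is therefore unique continuation for (\ref{beltrami}).

When $n=2$, unique continuation follows from the measurable Riemann mapping theorem. When $n\geq3$ and $G=H=I$, it follows from Liouville's theorem; see \cite{IMbook}. For measurable coefficients in higher dimensions, the closest earlier work is that of Martin \cite{Martin99,Martin02}, surveyed in \cite{MartinSurvey}. He proved the Hilbert--Smith conjecture for quasiconformal actions and deduced unique continuation for homeomorphic solutions $f_1,f_2$ with the same domain and the same image. In that case $f_2^{-1}\circ f_1$ generates a transformation group. In general this map is only defined locally, and its orbits may leave its domain. To our knowledge the general problem has remained open. Our main result settles it.

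\begin{theorem}\label{main}
Let $n\geq3$ and let $f_1,f_2$ be solutions of the same Beltrami system \textup{(\ref{beltrami})} on a domain $\Omega\subset\R^n$. Then $f_1\equiv f_2$ if any one of the following holds.
\begin{enumerate}
\item $f_1=f_2$ on a set of positive measure.
\item $f_1=f_2$ on a set of topological dimension at least $n-1$.
\item Both mappings are locally injective at a point $x_0$, and
\[ f_1(x)-f_2(x)=O(|x-x_0|^N)\quad\text{as } x\to x_0, \]
where $N$ is a constant depending only on $n$ and $\Lambda$.
\end{enumerate}
\end{theorem}

The next theorem lists some consequences for iteration. By a rotation domain we mean a Fatou component on which some subsequence of the iterates tends to the identity.

\begin{theorem}\label{dynamics}
Let $n\geq3$ and let $f$ be a $K$-uqr self-map of $\R^n$ or $\Sn$ which is neither constant nor injective.
\begin{enumerate}
\item The periodic points of $f$ form a set of measure zero. In particular, no iterate of $f$ is the identity on a non-empty open set.
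\item There is $N=N(n,K)$ such that $f^k(x)=x+O(|x-x_0|^N)$ does not hold for any $k\geq1$ and $x_0\in\R^n$.
\item On each rotation domain, the limit functions of the iterates include a group isomorphic to the circle.
\end{enumerate}
\end{theorem}

Both results rest on a theorem about flows. A \emph{local flow} on $\R^n$ is a continuous map $(t,x)\mapsto\ph_t(x)\in\R^n$, defined on an open set which meets each line $\R\times\{x\}$ in an interval $I_x\ni0$, such that
\[ \ph_0(x)=x,\qquad I_{\ph_t(x)}=I_x-t,\qquad \ph_s(\ph_t(x))=\ph_{s+t}(x). \]
An orbit tends to infinity as $t$ approaches a finite endpoint of $I_x$. We call the local flow $K$-quasiconformal if each $\ph_t$ is $K$-quasiconformal on its set of definition.

\begin{theorem}\label{flows}
If $n\geq3$, then every $K$-quasiconformal local flow on $\R^n$ is the restriction of a one-parameter group of $K$-quasiconformal homeomorphisms of $\Sn$.
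\end{theorem}

To deduce Theorem \ref{main}, we measure how close a map is to the identity by the number of iterates needed to move a ball a definite amount. This idea comes from Gleason's work on Hilbert's fifth problem \cite{Gleason}. We prove a doubling inequality for this number by a rescaling argument in the manner of Zalcman \cite{Zalcman}, in which the limit object is a local flow. Theorem \ref{flows} and the doubling inequality are analogous, respectively, to Zorich's global homeomorphism theorem \cite{Zorich} and the injectivity radius theorem of Martio, Rickman and V\"ais\"al\"a \cite{MRV}. Like Zorich, we use the fact that infinity has zero conformal capacity.

Theorem \ref{dynamics} (ii) shows that local dynamics is more restricted in space than in the plane. It suggests a question which we do not answer. \emph{If $n\geq3$, must a fixed point in the Julia set of a uqr mapping either be repelling or attract a non-empty open set?}

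\begin{rem}\mbox{}
\begin{enumerate}
\item The dimension in Theorem \ref{main} (ii) is sharp, because a rotation can fix an $(n-2)$-plane.
\item The polynomials $z+z^m$ show that the order of contact cannot be bounded when $n=2$. Theorem \ref{flows} also fails in the plane, for the flow of $\dot z=z^3$.
\item The constant $N$ in Theorem \ref{main} must depend on $\Lambda$. Conjugating a parabolic M\"obius map $x+O(|x|^2)$ by the stretch $x\mapsto|x|^{a-1}x$ gives a map $x+O(|x|^{1+a})$ which solves the same Beltrami system as the identity.
\item These results do not reduce to Liouville's theorem by a change of variable: for $n\geq3$ there are quasiconformal groups which are not conjugate to M\"obius groups \cite{Tukia}. Unique continuation also fails for scalar elliptic equations in these dimensions, even with H\"older continuous coefficients \cite{Plis}.
\end{enumerate}
\end{rem}

\section{Results needed for the proofs}

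Throughout, $n\geq3$. If $B=B(x,r)$ is an open Euclidean ball, then $sB=B(x,sr)$. We say that $g$ \emph{moves $S$ by at most $\delta$} if $g$ is defined on $S$ and $|g(x)-x|\leq\delta$ there. Quasiconformal maps are sense-preserving, and $K$ bounds the maximal dilatation. We use the compactness theorems for quasiconformal maps \cite{V1} without comment.

A non-constant quasiregular map is discrete and open, and images and pre-images of null sets are null. Its branch set is a closed null set of topological dimension at most $n-2$; see \cite{Rickman}. A closed nowhere dense set has dimension at most $n-2$ if and only if it separates no domain \cite{Alexandroff,HW}.

By \cite{V2}, there is a homeomorphism $\eta$ of $[0,\infty)$, depending only on $n$ and $K$, such that every $K$-quasiconformal embedding $g:2B\to\R^n$ satisfies
\begin{equation}\label{qs}
|y-x|\leq s|z-x|\quad\Longrightarrow\quad|g(y)-g(x)|\leq\eta(s)|g(z)-g(x)|
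\end{equation}
for $x,y,z\in B$.

\begin{theorem}[\cite{Martin99,Martin02}]\label{HS}
A locally compact group acting effectively by quasiconformal homeomorphisms on a connected Riemannian manifold is a Lie group.
\end{theorem}

We combine this with Newman's theorem, which says that a periodic homeomorphism of a connected manifold is the identity if it fixes a non-empty open set pointwise. See \cite{Dress} for that theorem and for the averaging argument below.

\begin{lemma}\label{small}
Let $\Gamma$ be a group of $K$-quasiconformal homeomorphisms of a domain $V\subset\Sn$. If every element moves $B(0,1/2)$ by at most $1/10$, then $\Gamma$ is trivial.
\end{lemma}

\begin{proof}
The family $\Gamma$ is normal and has no constant limits, so its closure is a compact Lie group. If this is non-trivial, it contains an element $h$ of prime order $p$. The map $A=p^{-1}\sum_{j=1}^{p}h^j$ satisfies $A\circ h=A$ and moves the invariant set $V'=\bigcup_jh^j(B(0,1/4))$ by at most $1/10$. Hence $A|_{V'}$ has degree one at every $y\in B(0,1/10)$. If $h(y)\neq y$, then $h$ acts freely near $A^{-1}(y)\cap V'$, so this degree is divisible by $p$. Thus $h$ fixes $B(0,1/10)$ pointwise, contrary to Newman's theorem.
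\end{proof}

Let $\Omega\subset\R^n$ be open. Call an embedding $g:\Omega\to\R^n$ \emph{$K$-uqc} if each iterate $g^j$, $j\in\Z$, is $K$-quasiconformal wherever it is defined. We do not assume that $g(\Omega)\subset\Omega$. For a ball $B$ of radius $r$, let $T(B)\in\{1,2,\ldots,\infty\}$ be maximal such that
\[ g^j\text{ moves $B$ by at most $r/10$ whenever } |j|<T(B). \]
For a local flow, let $\theta(B)$ be maximal such that $\ph_t$ moves $B$ by at most $r/10$ whenever $|t|<\theta(B)$.

\begin{lemma}\label{slow}
For each $\delta>0$ there is $c=c(\delta,n,K)>0$ with the following property. If $g$ is $K$-uqc, $B$ has radius $r$ and $|j|\leq cT(B)$, then $g^j$ moves $\frac34B$ by at most $\delta r$. The same holds for the maps $\ph_t$ of a $K$-quasiconformal local flow when $|t|\leq c\theta(B)$.
\end{lemma}

\begin{proof}
Take $B=B(0,1)$. If the first statement fails, there are maps $g_i$ and integers $j_i$ such that $g_i^{j_i}$ moves a point of $\frac34B$ by more than $\delta$, while $g_i^{lj_i}$ moves $B$ by at most $1/10$ for $|l|\leq i$. Along a subsequence, $g_i^{lj_i}$ converges on $B$ to a $K$-quasiconformal embedding $h_l$ for each $l\in\Z$. The $h_l$ form a group of homeomorphisms of the domain $\bigcup_lh_l(B(0,4/5))$. Since $h_1$ is not the identity, this contradicts Lemma \ref{small}. For the second statement take $g=\ph_t$ and $j=1$.
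\end{proof}

In particular, if $T(B)=\infty$ then $g$ is the identity on $\frac34B$.

An arc has \emph{bounded turning} with constant $L_0$ if the diameter of each subarc is at most $L_0$ times the distance between its endpoints. Such an arc is a quasisymmetric image of a segment \cite{TV}. Since $n\geq3$, its complement is a uniform domain, with constant depending only on $n$ and $L_0$ \cite{V3}. Parts (i) and (ii) of the next theorem follow at once, and part (iii) follows from the extension theorem of Jones.

\begin{theorem}[\cite{V3,Jones}]\label{arcs}
Let $\gamma\subset\R^n$ be an arc of bounded turning with constant $L_0$. There is $L=L(n,L_0)\geq\max\{L_0,10\}$ such that the following hold.
\begin{enumerate}
\item Every ball of radius $s$ contains a point at distance at least $s/L$ from $\gamma$. In particular, $\gamma$ is a null set.
\item Any two points $x,y$ at distance at least $s>0$ from $\gamma$ are joined by a path of length at most $L|x-y|$ which stays at distance at least $s/L$ from $\gamma$.
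\item Every function in $W^{1,n}(\R^n\setminus\gamma)$ belongs to $W^{1,n}(\R^n)$.
\end{enumerate}
\end{theorem}

We also need three classical facts about continuous group actions. The second follows from Borel's dimension formula and the third is a case of the localization theorem. Cohomology has coefficients in $\Z/p$, where $p$ is prime, and $H^*_\Gamma$ denotes equivariant cohomology.

\begin{theorem}[\cite{Borel,Hsiang}]\label{borel}
Let $\Gamma=(\Z/p)^m$.
\begin{enumerate}
\item An action of a torus on $\Sn$ has only finitely many isotropy subgroups.
\item If $\Gamma$ acts non-trivially on $\Sn$, then some point has an isotropy subgroup of index $p$.
\item If $\Gamma$ acts without a global fixed point on a compact metric space $Y$, then $H^*(B\Gamma)\to H^*_\Gamma(Y)$ is not injective.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{main}}

Here we use Theorem \ref{flows}, whose proof in Section 5 depends only on Section 2. We begin with the doubling inequality.

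\begin{lemma}\label{doubling}
There are constants $C_0,R_0$, depending only on $n$ and $K$, such that every $K$-uqc embedding $g:\Omega\to\R^n$ satisfies
\[ T(B)\leq C_0\,T(2B)\quad\text{whenever } R_0B\subset\Omega. \]
\end{lemma}

\begin{proof}
Choose an integer $C_0\geq2$ such that no homeomorphism $h$ of $\Sn$ with $K$-quasiconformal iterates has both of the properties
\begin{equation}\label{forbidden}
\begin{gathered}
h^j\text{ moves $B(0,1)$ by at most $1/10$ for } |j|\leq C_0,\\
|h(x)-x|\geq1/5\text{ for some $x$ with } |x|\leq2.
\end{gathered}
\end{equation}
Such an integer exists, since otherwise a limit of these maps would contradict Lemma \ref{small}. Call a ball $B$ \emph{bad} if $T(B)>C_0T(2B)$, and call the finite number $T(2B)$ its \emph{height}.

We first claim that for each $k$ there is $R(k)$, independent of $g$, such that no bad ball $B$ of height at most $k$ satisfies $R(k)B\subset\Omega$. Otherwise there are $K$-uqc maps $g_i$, defined at least on $B(0,i)$, for which $B(0,1)$ is bad of a fixed height $k'$. These maps move $B(0,1)$ by at most $1/10$. Hence a subsequence converges, together with all iterates, to a quasiconformal homeomorphism $g$ of $\R^n$. One of the maps $g^{\pm k'}$ then satisfies (\ref{forbidden}). This proves the claim.

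Suppose that the lemma is false. Then for every $i$ there are a map $g_i:\Omega_i\to\R^n$ and a bad ball $B$ with $4iB\subset\Omega_i$. If some bad ball centred in $iB$ has half the radius of $B$ and no greater height, replace $B$ by that ball, and repeat. The inclusion $4iB\subset\Omega_i$ is preserved and the centres stay in a compact subset of $\Omega_i$. By the claim, the process stops. Rescale so that the final ball is $B(0,1)$, and let $k_i$ be its height. The claim also shows that $k_i\to\infty$.

Because the process has stopped,
\[ T(B(x,1))\geq\min\{k_i,\ T(B(x,1/2))/C_0\}\quad\text{for } |x|<i. \]
Lemma \ref{slow} gives $T(B(x,1/2))\geq c\,T(B(y,1))$ when $|x-y|\leq1/4$. Starting from $T(B(0,1))\geq k_i$ and alternating these inequalities, we find $c_1=c_1(n,K)>0$ such that
\begin{equation}\label{spread}
T(B(x,1))\geq c_1^{1+|x|}k_i\quad\text{for } |x|<i.
\end{equation}

Consider the maps $(t,x)\mapsto g_i^{\lfloor tk_i\rfloor}(x)$. By (\ref{spread}), on any bounded set they are defined and equicontinuous in $x$, provided that $|t|$ is small and $i$ is large. By Lemma \ref{slow}, $g_i^{j_i}$ tends locally uniformly to the identity whenever $j_i=o(k_i)$. Hence a subsequence converges locally uniformly, on a neighbourhood of $\{0\}\times\R^n$, to a continuous map which obeys the group law for small times. Continuing each orbit as far as possible gives a local flow $\ph$. By composition, the convergence holds on every compact subset of the domain of $\ph$. Thus $\ph$ is $K$-quasiconformal, and Theorem \ref{flows} extends it to $\Sn$.

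Since $B(0,1)$ is bad, $\ph_t$ moves it by at most $1/10$ for $|t|\leq C_0$. If $|\ph_t(x)-x|<1/5$ for all $|t|\leq1$ and $|x|\leq2$, then $g_i^j$ would move $B(0,2)$ by at most $1/5$ for $|j|\leq k_i$ and large $i$. This contradicts the definition of $k_i$. Hence some $\ph_t$ with $|t|\leq1$ satisfies (\ref{forbidden}), which is impossible.
\end{proof}

\begin{lemma}\label{local}
Let $g$ be a $K$-uqc embedding of a domain $\Omega$, other than the identity, and put $N_0=1+\log_2C_0$. Then the fixed points of $g$ form a null set, and there is no $x_0\in\Omega$ at which $g(x)=x+o(|x-x_0|^{N_0})$.
\end{lemma}

\begin{proof}
Let $U$ be the interior of the set of fixed points. If $x\in U$, then $T=\infty$ for small balls centred at $x$. By Lemmas \ref{doubling} and \ref{slow}, $g$ is the identity on $B(x,r/2)$ whenever $B(x,R_0r)\subset\Omega$. Thus $U$ is closed in $\Omega$, and so $U$ is empty. It follows that $T(B)<\infty$ for every ball $B$.

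Suppose that $B$ has radius $r$ and that $g,\ldots,g^k$ move $2B$ by at most $\delta r$, where $0<\delta\leq1/10$. By degree theory their inverses move $\frac32B$ by at most $\delta r$. Composing up to $\lfloor1/(10\delta)\rfloor$ of these maps gives
\begin{equation}\label{lower}
T(B)\geq k/(20\delta).
\end{equation}

Now suppose that $x_0$ is a density point of the set of fixed points. Let $B=B(x_0,r)$ and $k=\max\{1,T(4B)-1\}$, so that $k\geq T(4B)/2$. For small $r$ the maps $g,\ldots,g^k$ are defined on $4B$, and they fix an $o(r)$-dense subset of $2B$. By (\ref{qs}) they all move $2B$ by $o(r)$, uniformly. Then (\ref{lower}) gives $T(B)/T(4B)\to\infty$ as $r\to0$, contrary to Lemma \ref{doubling}.

Finally, for any $x_0\in\Omega$, Lemma \ref{doubling} gives $T(B(x_0,r))=O(r^{1-N_0})$ as $r=2^{-l}\to0$. If $g(x)=x+o(|x-x_0|^{N_0})$, then (\ref{lower}) holds with $k=1$ and $\delta=o(r^{N_0-1})$, a contradiction.
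\end{proof}

We now prove Theorem \ref{main}. Let $X=\{f_1=f_2\}$. If one solution is constant and (i) or (ii) holds, then the other is not discrete and so is the same constant. We may therefore assume that neither is constant. Let $Y$ be the complement in $\Omega$ of the two branch sets. This is a connected open set of full measure.

On a small ball about a point of $X\cap Y$ we can form the embedding $g=f_2^{-1}\circ f_1$ which fixes that point. By the chain rule, every iterate of $g$ satisfies (\ref{beltrami}) with $H=G$ wherever it is defined. Hence $g$ is $K$-uqc with $K=K(n,\Lambda)$. Lemma \ref{local} shows that the interior of $X\cap Y$ is closed in $Y$. Consequently $f_1\equiv f_2$ as soon as $X$ has an interior point.

In case (i), Lemma \ref{local} shows that any density point of $X\cap Y$ is an interior point. In case (iii), the local inverse of $f_2$ is H\"older continuous with an exponent $\alpha=\alpha(n,\Lambda)$, so $g(x)=x+O(|x-x_0|^{\alpha N})$. Taking $N>N_0/\alpha$ makes $x_0$ an interior point.

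In case (ii), suppose that $X$ has empty interior. Then $X$ separates some subdomain $\Omega_0$. Let $V$ be a component of $\Omega_0\setminus X$, and define $f_3$ to be $f_1$ on $V$ and $f_2$ on $\Omega_0\setminus V$. Since $f_1-f_2$ is continuous and vanishes on $\partial V\cap\Omega_0$, the map $f_3$ is continuous and lies in $W^{1,n}_{loc}(\Omega_0)$. Its derivative is $f_1'$ almost everywhere on $V$ and $f_2'$ almost everywhere else. Thus $f_3$ is a solution which agrees with each of $f_1$ and $f_2$ on a non-empty open set. By case (i), $f_1=f_3=f_2$ on $\Omega_0$, a contradiction. \qed

\section{Proof of Theorem \ref{dynamics}}

Fix $k\geq1$ and let $Y$ be the set of points of $\R^n$ at which $f^k$ is locally injective. This is a domain of full measure. Near each of its fixed points in $Y$, the map $f^k$ restricts to a $K$-uqc embedding. By Lemma \ref{local}, the set of points near which $f^k$ is the identity is both open and closed in $Y$. It is empty because $f$ is not injective.

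\begin{description}
\item[Part (i).] Lemma \ref{local} now shows that the fixed points of $f^k$ form a null set. Take the union over $k$.

\item[Part (ii).] Put $N=N_0+1$. If $f^k(x)=x+O(|x-x_0|^N)$, then $f^k$ has local degree one at $x_0$. Hence $x_0\in Y$, and Lemma \ref{local} gives a contradiction.

\item[Part (iii).] A rotation domain $U$ is periodic, say of period $k$. Since iterates of $f^k$ tend to the identity, $f^k$ is a homeomorphism of $U$. The closure $\Gamma$ of the group that it generates consists of $K$-quasiconformal maps, so $\Gamma$ is locally compact and hence a Lie group. By part (i), $\Gamma$ is not discrete. A non-discrete locally compact group with a dense cyclic subgroup is compact, and the positive powers of the generator are dense in it. Thus $\Gamma$ consists of limit functions and contains a circle. \qed
\end{description}

\section{Proof of Theorem \ref{flows}}

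We first show that short pieces of orbits have bounded turning. We then use a linking argument to show that only countably many orbits reach infinity in finite time. One of these will provide a chart for the flow at infinity.

\begin{lemma}\label{global}
Let $(\psi_t)_{t\in\R}$ be a non-trivial flow of $K$-quasiconformal homeomorphisms of $\R^n$ for which the forward orbit of $0$ is bounded. Then $\theta(B(0,R))$ does not tend to infinity as $R\to\infty$.
\end{lemma}

\begin{proof}
Suppose that it does. By Lemma \ref{slow},
\begin{equation}\label{sublinear}
\psi_t(x)-x=o(|x|)\quad\text{as } x\to\infty,\text{ uniformly for bounded } t.
\end{equation}
Choose a ball $B$ centred at $0$ such that $\frac14B$ contains the forward orbit of $0$.

Assume first that $\diam\psi_t(B)$, $t\geq0$, is not bounded away from both $0$ and $\infty$. By (\ref{qs}), some $h=\psi_{\pm t}$ maps $\overline B$ into $\frac12B$. Take $x\in\partial B$ and put $x_j=h^{-j}(x)$. For $0\leq l<j$, applying (\ref{qs}) to $h^{-j}$ gives
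\[ |x_j-x_l|\geq c\diam h^{-j}(B)\geq c\max\{|x_j|,\diam B\}, \]
with $c>0$ independent of $j$ and $l$. Thus $x_j\to\infty$ and $|h(x_j)-x_j|\geq c|x_j|$, contrary to (\ref{sublinear}).

The closure of the flow is therefore a compact connected abelian group. By Theorem \ref{HS} it is a torus $\mathbb T$, of dimension $m\geq1$ say. Using Theorem \ref{borel} (i), choose a prime $p$ which does not divide the number of components of any isotropy subgroup. Let $\Gamma\cong(\Z/p)^m$ be the $p$-torsion subgroup of $\mathbb T$.

Conjugate the action of $\Gamma$ by $x\mapsto x/R_i$, where $R_i\to\infty$, to obtain actions $\rho_i$. The $\rho_i$-orbit of $0$ shrinks to $0$, and no periodic map sends $B(0,1)$ into $B(0,1/2)$. So by (\ref{qs}) a subsequence converges to an action $\rho$ on $\Sn$ which fixes $0$ and $\infty$. It is non-trivial by Lemma \ref{small}. Theorem \ref{borel} (ii) gives a point $y\in\R^n\setminus\{0\}$ whose isotropy group $\Gamma'$ under $\rho$ has index $p$.

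We claim that $\rho_i(\Gamma')$ has fixed points $y_i\to y$. This is a standard argument of Smith theory, and there is nothing to prove if $\Gamma'$ is trivial. Choose arbitrarily small balls $B_0,\ldots,B_n$ centred at $y$ with $\rho(\Gamma')\overline{B_k}\subset B_{k+1}$. For large $i$ the invariant open sets $V_k=\rho_i(\Gamma')B_k$ are connected, and $V_k\subset B_{k+1}\subset V_{k+1}$. Restriction from $V_{k+1}$ to $V_k$ is therefore zero on cohomology of positive degree. Write the bottom row of the $r$th page of the Serre spectral sequence for $H^*_{\Gamma'}(V_k)$ as $H^*(B\Gamma')/I_r(V_k)$. Restriction vanishes on all the other rows, so
\[ I_{r+1}(V_{k+1})\subset I_r(V_k)\quad\text{for } r\geq2. \]
Open subsets of $\R^n$ have no cohomology in degrees $n$ and above. Hence $I_\infty(V_{n-1})=I_{n+1}(V_{n-1})\subset I_2(V_0)=0$. By Theorem \ref{borel} (iii), $\overline{V_{n-1}}$ contains a fixed point. This proves the claim.

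The isotropy group of $x_i=R_iy_i$ in $\mathbb T$ contains $\Gamma'$, so by the choice of $p$ it has dimension at least $m-1$. Since $\rho(\Gamma)$ does not fix $y$, the $\mathbb T$-orbit of $x_i$ is a circle of diameter at least $c|x_i|$ for large $i$, where $c>0$. There are only finitely many isotropy groups, so the flow runs round these circles in bounded time. This contradicts (\ref{sublinear}).
\end{proof}

From now on $\ph$ is a $K$-quasiconformal local flow on $\R^n$.

\begin{lemma}\label{box}
Suppose that $x_0$ is not fixed by the flow. There are $a>0$ and a ball $W$ centred at $x_0$ such that, for $0<|t|\leq4a$, the map $\ph_t$ is defined and has no fixed point on $\overline W$, and the following hold.
\begin{enumerate}
\item If $\overline{B(x,r)}\subset W$, $|t|\leq4a$ and $|\ph_t(x)-x|\leq r$, then
\[ |\ph_t(y)-\ph_t(x)|\leq2\eta(s)r\quad\text{whenever } |y-x|\leq sr,\ s\leq1. \]
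\item The arcs $\gamma_x=\{\ph_t(x):|t|\leq2a\}$, $x\in W$, have bounded turning with a common constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $b>0$ and a ball $W_1$ about $x_0$ such that $\ph_t$ is defined on $2W_1$ for $|t|\leq b$ and has no fixed point in $\overline{W_1}$ for $b/2\leq|t|\leq b$. Taking multiples of $t$, we see that it has none for $0<|t|\leq b$.

Let $\overline{B(x,r)}\subset W_1$, $0<|t|\leq b$ and $|\ph_t(x)-x|\leq r$. Some point of $\partial B(x,r)$ is mapped within distance $2r$ of $\ph_t(x)$. Otherwise $\ph_{-t}$ would map $\overline{B(x,r)}$ into itself and have a fixed point there. The estimate in (i) now follows from (\ref{qs}).

For $x\in\frac12W_1$ write $\theta(x,r)=\theta(B(x,r))$, and let $\sigma(x,r)$ be the first $t>0$ at which $|\ph_t(x)-x|=r$. Then $\theta\leq\sigma$, and $\sigma\to0$ uniformly as $r\to0$. We consider only $r\leq r_*$, where $r_*$ is small. The estimate just proved gives $|\ph_t(x)-x|\leq(1+2\eta(1))r$ for $0\leq t\leq2\sigma(x,r)$. Hence
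\begin{equation}\label{sigma}
\sigma(x,Ar)\geq2\sigma(x,r),\qquad A=2+2\eta(1).
\end{equation}

Given $x_i\in\frac12W_1$ and $r_i\to0$, put $\theta_i=\theta(x_i,r_i)$ and
\[ \psi^i_t(y)=\big(\ph_{\theta_it}(x_i+r_iy)-x_i\big)/r_i. \]
For $|t|\leq1$ these maps are $K$-quasiconformal on balls exhausting $\R^n$ and move $B(0,1)$ by at most $1/10$. If $t_i\to0$, then every limit of $\psi^i_{t_i}$ is the identity by Lemma \ref{small}. So a subsequence converges, locally uniformly in $(t,y)$, to a flow $\psi$ of $K$-quasiconformal homeomorphisms of $\R^n$. We call it a \emph{tangent flow}. It is non-trivial by the definition of $\theta_i$.

We claim that $q=\sigma/\theta$ is bounded. It is bounded when $r$ is bounded away from zero. So if the claim fails, we can choose $x_i$ and $r_i\to0$ such that
\[ q(x_i,r_i)\to\infty,\qquad q(x_i,r)\leq2q(x_i,r_i)\quad\text{for } r_i\leq r\leq r_*. \]
In a tangent flow the forward orbit of $0$ is then bounded. By Lemma \ref{global}, there are a constant $J$ and arbitrarily large $R$ such that
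\begin{equation}\label{fast}
\theta(x_i,Rr_i)\leq J\theta_i\quad\text{for large } i.
\end{equation}
Take $R\geq A^l$, where $2^l>2J$. Then (\ref{sigma}) and (\ref{fast}) give $q(x_i,Rr_i)>2q(x_i,r_i)$. This contradiction proves the claim.

Choose $a\leq b/4$ and $W$ so that $\gamma_x\subset\frac12W_1$ for $x\in W$. If (ii) fails, there are $x_i\in\frac12W_1$ and $t_i\in(0,4a]$ with
\[ |\ph_{t_i}(x_i)-x_i|=o(r_i),\qquad r_i=\max_{0\leq t\leq t_i}|\ph_t(x_i)-x_i|. \]
The absence of fixed points forces $t_i\to0$, so $r_i\to0$. Also $t_i\geq\theta_i$. Passing to a subsequence, we obtain a tangent flow in which the forward orbit of $0$ is bounded. This is clear if $t_i/\theta_i\to\infty$, and otherwise the orbit is periodic. For a suitable large $R$ we then have both (\ref{fast}) and $\sigma(x_i,Rr_i)/\theta_i\to\infty$. This contradicts the claim.
\end{proof}

If all orbits are defined for all time, then Theorem \ref{flows} follows by letting the flow fix infinity. Otherwise, after reversing time if necessary, some orbit \emph{escapes}, meaning that $\tau(x)=\sup I_x$ is finite at its points. Choose $t_*>0$ smaller than some finite value of $\tau$, and set
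\[ E=\{x:\tau(x)\leq t_*\},\qquad D=\R^n\setminus E. \]
Both sets are non-empty and $E$ is closed. No point of $E$ is periodic. Fix $x_0\in\partial E$, take $a$ and $W$ from Lemma \ref{box}, and let $L$ be the constant of Theorem \ref{arcs} for the arcs $\gamma_x$.

\begin{lemma}\label{goodpoint}
There are a point $z\in E\cap W$, points $y_i\in D$ tending to $z$ and radii $r_i\to0$ with the following properties.
\begin{enumerate}
\item The sets $A_i=\{x\in B(z,r_i):\dist(x,\gamma_z)>r_i/(10L)\}$ lie in $D$.
\item The spherical diameter of $\ph_t(A_i\cup\{y_i\})$ tends to zero, uniformly for $0\leq t\leq t_*$.
\item The sequence $\ph_{t_*}(y_i)$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\R^n$ the conformal metric with density
\[ \varrho(x)=\frac{1}{(2+|x|)\log(2+|x|)}. \]
This metric is complete, it dominates a multiple of the spherical metric, and its volume measure $v$ is finite. Write $D_t$ for the domain of $\ph_t$, and define finite, absolutely continuous measures by
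\[ \mu(S)=\int_{-a}^{t_*+a}v(\ph_t(S\cap D_t))\,dt,\qquad \nu(S)=v(\ph_{t_*}(S\cap D)). \]
The \emph{tube} of a ball $B\subset W$ is the set $\widehat B=\bigcup_{|s|<a}\ph_s(B)$. Since $\ph_t(B\cap D)\subset\ph_{t-s}(\widehat B\cap D_{t-s})$ for $|s|<a$, we have
\begin{equation}\label{tube}
v(\ph_t(B\cap D))\leq\mu(\widehat B)/(2a)\quad\text{for } 0\leq t\leq t_*.
\end{equation}

Put $M=10L$. Choose $\kappa>0$, and then $\lambda>0$, so that
\begin{equation}\label{constants}
2L\kappa+6\eta(\kappa)<\frac1{10L},\qquad 2M(\lambda+2\eta(\lambda))<\kappa.
\end{equation}
We shall construct points $y_i\in D$ and $z_i\in E$ with
\[ |y_i-z_i|=\dist(y_i,E)=r_i=\lambda^ir_0, \]
such that the balls $B_i=B(z_i,2Mr_i)$ are nested. To begin, take $y_0\in D$ so close to $x_0$ that $3B_0\subset W$ and $r_0<\min_{\overline W}|\ph_a(x)-x|$.

Given $y_i$ and $z_i$, let $U_i$ be the component containing $y_i$ of
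\[ \{x\in B(z_i,Mr_i):\dist(x,E)>r_{i+1}\}. \]
Call $w\in E$ a \emph{candidate} if $|y-w|=r_{i+1}$ for some $y\in\overline{U_i}$. If $w\in B(z_i,Mr_i)$ is a nearest point of $E$ to some point of $U_i$, then the segment between them shows that $w$ is a candidate. In particular $z_i$ is one. We shall take $z_{i+1}$ to be a candidate and $y_{i+1}\in\overline{U_i}$ to be a corresponding point $y$. Then $\overline{B_{i+1}}\subset B_i$. There are two cases.

\smallskip
\emph{Case 1: some candidate $w$ satisfies $\dist(w,\gamma_{z_i})\geq\kappa r_i$.}
The balls of radius $2Mr_{i+1}$ about $z_i$ and $w$ have disjoint tubes. Otherwise $\ph_t(x)=x'$ for some $|t|<2a$, with $x$ in the first ball and $x'$ in the second. Lemma \ref{box} (i), with $r=2Mr_i$ and $s=\lambda$, would then give
\[ |\ph_t(z_i)-w|\leq2M(\lambda+2\eta(\lambda))r_i<\kappa r_i. \]
We may therefore choose $z_{i+1}\in\{z_i,w\}$ so that $\mu(\widehat B_{i+1})\leq\frac12\mu(\widehat B_i)$.

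\smallskip
\emph{Case 2: all candidates lie at distance less than $\kappa r_i$ from $\gamma_{z_i}$.}
A path in $B(z_i,Mr_i)$ can now leave $U_i$ only at distance less than $2\kappa r_i$ from $\gamma_{z_i}$. By Theorem \ref{arcs} (i), the ball $B(y_i,r_i/2)\subset U_i$ contains a point at distance at least $2L\kappa r_i$ from this arc. So Theorem \ref{arcs} (ii) gives
\begin{equation}\label{shell}
\{x\in B(z_i,3r_i):\dist(x,\gamma_{z_i})\geq2L\kappa r_i\}\subset U_i.
\end{equation}
The forward orbit of $z_i$ lies in $E$ and contains a point at distance $r_i$ from $z_i$. Within distance $r_i/4$ of that point there is a point of the left side of (\ref{shell}). A nearest point of $E$ to the latter is a candidate $w$ with $r_i/2\leq|w-z_i|\leq3r_i/2$. The balls of radius $2Mr_{i+1}$ about $z_i$ and $w$ are disjoint, so we may choose $z_{i+1}\in\{z_i,w\}$ such that $\nu(B_{i+1})\leq\frac12\nu(B_i)$.

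\smallskip
This completes the construction. Let $z=\lim z_i=\lim y_i\in E$. The tubes $\widehat B_i$ decrease to a subset of the null set $\gamma_z$, so $\mu(\widehat B_i)\to0$. We claim that for large $i$,
\begin{equation}\label{diameter}
\diam_\varrho\ph_t(\overline{U_i})\leq C\,v(\ph_t(B_i\cap D))^{1/n}\quad\text{for } 0\leq t\leq t_*,
\end{equation}
with $C$ independent of $i$ and $t$. If $x\in\overline{U_i}$, then $B(x,r_{i+1})\subset B_i\cap D$. By (\ref{qs}) there is $c=c(n,K)>0$ such that $\ph_t(B(x,cr_{i+1}))$ lies in a ball $B'$ with $2B'\subset\ph_t(B_i\cap D)$. For large $i$, (\ref{tube}) shows that $2B'$ does not contain $B(0,2)$. Hence $\varrho$ varies by a bounded factor on $B'$, and $\diam_\varrho B'\leq Cv(B')^{1/n}$. The connected set $\overline{U_i}$ is covered by a bounded number of the balls $B(x,cr_{i+1})$, which proves (\ref{diameter}).

Recall that $y_i,y_{i+1}\in\overline{U_i}$. One of the two cases occurs in at least half of the first $i$ steps, so (\ref{tube}) gives $\nu(B_i)=O(2^{-i/2})$. By (\ref{diameter}) and completeness, $\ph_{t_*}(y_i)$ converges in $\R^n$. This is (iii).

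Suppose that Case 2 occurs only finitely often. Then $\mu(\widehat B_i)=O(2^{-i})$, and the same argument shows that all the points $\ph_t(y_i)$, $0\leq t\leq t_*$, lie in one compact set. So does $\ph_t(z)$ for $0\leq t<\tau(z)$, which is impossible since $\tau(z)\leq t_*$. Hence Case 2 occurs infinitely often. We keep only the large indices for which it occurs.

For such an index, $|z-z_i|<2r_i$ and there is $x\in\gamma_{z_i}$ with $|x-z|<2\kappa r_i$. Any point of $\gamma_{z_i}\cap B(z,2r_i)$ has the form $\ph_t(x)$ with $|t|\leq4a$ and $|\ph_t(x)-x|\leq3r_i$. For large $i$, the absence of fixed points in $\overline W$ forces $|t|\leq a$. By Lemma \ref{box} (i), the point lies within $6\eta(\kappa)r_i$ of $\ph_t(z)\in\gamma_z$. It follows from (\ref{constants}) and (\ref{shell}) that $A_i\subset U_i$. This gives (i), and (ii) follows from (\ref{tube}) and (\ref{diameter}).
\end{proof}

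\begin{lemma}\label{countable}
Only countably many orbits escape.
\end{lemma}

\begin{proof}
Take $z$, $y_i$, $r_i$ and $A_i$ from Lemma \ref{goodpoint}, and write $\tau=\tau(z)$. The orbits of $\ph$ are equicontinuous as paths in $\Sn$, because the flow is uniformly continuous for small times outside any neighbourhood of infinity. Along a subsequence, $t\mapsto\ph_t(y_i)$ therefore converges uniformly to a path $\omega:[0,t_*]\to\Sn$. On each component of $\omega^{-1}(\R^n)$ this path follows an orbit. We have $\omega(t)=\ph_t(z)$ for $t<\tau$, while $\omega(\tau)=\infty$ and $\omega(t_*)\neq\infty$. In particular $\tau<t_*$.

Let $\alpha=\{\ph_t(z):-a\leq t<\tau\}$. There is $t_1\in(\tau,t_*]$ such that
\begin{equation}\label{stop}
\omega(t_1)\neq\infty,\qquad\omega((\tau,t_1])\cap\alpha=\emptyset.
\end{equation}
Indeed, if $\omega$ meets $\alpha$ at a time $t>\tau$, then following the orbit backwards shows that it passes through $\ph_{-2a}(z)$ at a time in $(\tau,t)$. Let $t_1$ be the first time after $\tau$ at which $\omega$ passes through this point, or $t_*$ if there is none.

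Suppose that uncountably many orbits escape. Then we can choose a point $w$ on an escaping orbit which $\omega$ does not meet. Let $\alpha'$ be its forward orbit. The compact set $\omega([0,t_1])$ is a countable union of arcs and points, so it has dimension at most one. Since $n\geq3$, its complement in $\Sn$ is connected. Join $w$ to $\ph_{-a}(z)$ by a path $\beta$ in this complement. Let $\ell$ be the loop in $\Sn$ which comes in from infinity along $\alpha'$, follows $\beta$, and returns to infinity along $\alpha$. It passes through $z$ once, and near $z$ it coincides with $\gamma_z$.

We show that, for large $i$, some $(n-2)$-cycle $c_i$ in $A_i$ has non-zero linking number with $\ell$. Let $\gamma^\pm$ be the two halves into which $z$ divides $\gamma_z$, and put
\[ Y^\pm=\big(\Sn\setminus\overline{B(z,9r_i/10)}\big)\cup\{x:\dist(x,\gamma^\pm)<r_i/(5L)\}. \]
By bounded turning, a point within $r_i/(5L)$ of both halves lies in $B(z,r_i/2)$. So $z$ and $\infty$ lie in different components of $Y^-\cap Y^+$. The loop $\ell$ runs from $\infty$ to $z$ in $Y^-$ and back in $Y^+$. By the Mayer--Vietoris sequence, it is non-zero in $H_1(Y^-\cup Y^+;\mathbb Q)$. Choose a compact polyhedron $P$ with $\ell\subset\Sn\setminus A_i\subset P\subset Y^-\cup Y^+$. Alexander duality for $P$ provides the cycle $c_i$.

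For large $i$, the cycles $\ph_t(c_i)$, $0\leq t\leq t_1$, all avoid $\ell$. They avoid infinity because $A_i\subset D$. They avoid $\beta$ because they converge uniformly to $\omega(t)$. If one of them met $\alpha\cup\alpha'$, then $c_i$, which is disjoint from $\gamma_z$, would meet
\[ \{\ph_s(z):s\in I_z,\ s\geq-a-t_*,\ |s|\geq2a\}\ \cup\ \{\ph_s(w):s\in I_w,\ s\geq-t_*\}. \]
The times involved are bounded, so this set is closed in $\R^n$. It does not contain $z$, and hence it misses $c_i$ for large $i$.

Thus $\ph_{t_1}(c_i)$ also links $\ell$. But these cycles shrink to the point $\omega(t_1)$, which is not on $\ell$ by (\ref{stop}) and the choice of $w$ and $\beta$. This is a contradiction.
\end{proof}

We can now finish the proof of Theorem \ref{flows}. By Lemma \ref{countable}, the closed set $E$ is covered by countably many compact arcs of non-periodic orbits. Baire's theorem gives a point $z\in E$ and a ball $B$ centred at $z$ such that $E\cap2B$ lies in one of them. Apply Lemma \ref{box} at this point. After shrinking $B$, we have $E\cap2B\subset\gamma_z$, where $\gamma_z$ has bounded turning.

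Put $\tau=\tau(z)\leq t_*$. Then $\ph_\tau$ is a $K$-quasiconformal embedding of $2B\setminus\gamma_z$. Its restriction to $B\setminus\gamma_z$ omits an open set, so it becomes bounded after composition with a M\"obius map. Being injective and quasiconformal, this composition lies in $W^{1,n}(B\setminus\gamma_z)$. Multiplying by cut-off functions and using Theorem \ref{arcs} (iii), we see that it lies in $W^{1,n}_{loc}(B)$. Hence it extends to a quasiregular map of $B$. The extension is open, is injective off $\gamma_z$ and maps $\gamma_z\cap B$ to a null set, so it is injective. Thus $\ph_\tau$ extends to a quasiconformal embedding $\Psi:B\to\Sn$.

By continuity, $\Psi(\ph_{-s}(z))=\ph_{\tau-s}(z)$ for small $s>0$. Therefore $\Psi(z)=\infty$, and the maps $\Psi\circ\ph_s\circ\Psi^{-1}$ define a local flow by quasiconformal maps near infinity. For small times it agrees with $\ph$ on the dense subset $\Psi(B\setminus\gamma_z)$ of $\Psi(B)$, and hence near every finite point of $\Psi(B)$. The two local flows therefore combine to give a flow on $\Sn$, which is defined for all time by compactness.

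Each map of this flow is quasiconformal, being a composition of such maps. It agrees with $\ph_t$ outside a compact piece of the orbit of infinity. That piece is a finite union of quasiconformal images of subarcs of $\gamma_z$, and so is a null set. The extended flow is therefore $K$-quasiconformal. \qed

\end{document}
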